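\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ep}{\varepsilon}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{df}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\makeatletter
\@addtoreset{thm}{section}
\makeatother

\title{\textbf{Finiteness of microlocal solutions of semiclassical holonomic systems}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the microlocal solutions, modulo $O(h^\infty)$, of a semiclassical holonomic system with analytic symbols form a space of finite rank, uniformly in the energy. This settles the finiteness problem at arbitrarily degenerate singularities of analytic quantum integrable systems whose complexified moment map is equidimensional. As a consequence, the joint eigenvalues of such a system have bounded multiplicity, and so do their $O(h^\infty)$-clusters.
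\end{abstract}

{\renewcommand{\thefootnote}{}
\footnotetext{\textit{2020 MSC.} Primary 81Q20; Secondary 35A27, 32B20, 34E20, 58J50.}
\footnotetext{\textit{Keywords and phrases:} holonomic systems, quantum integrable systems, microlocal solutions, joint spectrum, subanalytic.}}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

A system of linear analytic differential equations in $n$ variables is holonomic when its complex characteristic variety has dimension $n$. By a theorem of M.~Kashiwara (\cite{kashiwara}), its local solution spaces are then finite dimensional, however singular this variety may be. The semiclassical counterparts of these systems arise in quantum integrability. If $P_1,\dots,P_n$ are commuting $h$-pseudodifferential operators on a manifold of dimension $n$, the characteristic set of the equations $(P_j-E_j)u=0$ is a fibre of the moment map $p=(p_1,\dots,p_n)$. The relevant solutions are now the microlocal ones, that is, families $u_h$ which satisfy the equations up to $O(h^\infty)$ in a region of phase space. Bohr--Sommerfeld rules are obtained by gluing them, and they reduce the spectral problem to finite dimensional linear algebra because these solutions depend on finitely many constants.

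Let us recall what is known about this last point. At a regular point of $p$ the microlocal solutions have rank one. The joint spectrum near regular values was described by Y.~Colin de Verdi\`ere and A.-M.~Charbonnel (\cite{cdv80,charbonnel}). At a hyperbolic point in one degree of freedom the rank is two, as shown by Y.~Colin de Verdi\`ere and B.~Parisse (\cite{cp94,cp99}). Non-degenerate singularities in higher dimension were treated by S.~V\~u Ng\d{o}c, partly with Y.~Colin de Verdi\`ere (\cite{vungoc00,cv03,vungoc06}). Later, in \cite{cdv03}, Colin de Verdi\`ere began the study of degenerate singularities through their versal unfoldings, mainly in one degree of freedom. All these works rest on normal forms. To our knowledge, it has remained open whether the rank is finite at a general degenerate singularity. The corresponding global question is whether the multiplicities of the joint eigenvalues are bounded, a property which appears as a hypothesis in the work of J.~Toth and S.~Zelditch (\cite{tz}).

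Kashiwara's theorem does not answer these questions, since approximate solutions can be more numerous than exact ones. The equation $hu'+\varphi'u=0$ has one exact solution, but it has a microlocal solution concentrated at each local minimum of $\varphi$. When $\varphi$ depends on $h$, many minima may converge to the same point. The constructibility theorem for deformation quantization modules (\cite{ks}) concerns solutions which are formal series in $h$, so it does not apply to arbitrary families $u_h$ either.

In the present article we answer both questions positively, for analytic systems whose complex fibres have dimension $n$. No condition is put on the type of the singularities, and the fibres may be non-reduced. We show that a microlocal solution is determined by a bounded number of linear measurements (Theorem \ref{thm:main}). For this, the operators need not commute or be self-adjoint. It follows that, for an explicit $N$, a ball of radius $h^{N+1}$ contains a bounded number of joint eigenvalues. In particular, every joint quasimode is a superposition of boundedly many eigenfunctions. By V.~Arnold's examples (\cite{arnold}), it need not be close to a single one. For smooth symbols we obtain the bound $O(h^{-\ep})$, which is optimal. We also show that a condition on the real fibres would not be enough.

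The proof uses no normal form for $p$. Its main ingredient is an approximate diagonalization of subanalytic families of ordinary differential systems, with a loss whose exponent depends only on the rank. It combines classical devices: cyclic vectors and block splitting (see \cite{wasow,kedlaya}), a comparison of frames in the spirit of \cite{gl}, and N.~Levinson's dichotomy argument (\cite{levinson}). Related finiteness theorems over non-archimedean fields are found in \cite{baldassarri,pulita}. The passage to several variables is similar to the construction of roadmaps in \cite{canny}, and the passage to smooth coefficients follows Y.~Yomdin (\cite{yomdin}).

The article has three sections. The first one collects the facts we need on subanalytic families, semiclassical operators and division. In the second one we prove the main theorem, treating in turn ordinary differential systems, connections and characteristic points. The third one contains the applications and the examples.

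\section{Notations and review}

\subsection{Subanalytic families}

We write \emph{subanalytic} for globally subanalytic, that is, definable in the o-minimal structure $\R_{an}$. We refer to \cite{dm} for the following facts.
\begin{enumerate}
\item A subanalytic map is analytic on each cell of a finite cell decomposition of its domain.
\item In a subanalytic family of sets, the number of connected components is bounded.
\item A surjective subanalytic map has a subanalytic section.
\end{enumerate}
By the last fact, singular value decompositions, Schur triangularizations and orthonormal bases of spectral subspaces can be chosen subanalytically.

Let $Z\subset\R^k\times(-1,1)$ be subanalytic. Its points are denoted by $(a,t)$, and a prime denotes $\partial_t$. A subanalytic subset of $\R^k\times\R$ is called \emph{thin} if its fibres over $\R^k$ are finite. Outside a thin set, the fibres of $Z$ are open and a given subanalytic function is analytic in $t$. Identities and inequalities between subanalytic functions on $Z$ are understood outside a thin set. We write $f\lesssim g$, or $f=O(g)$, if $|f|\le Cg$ for a constant $C$ independent of $(a,t)$.

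\begin{df}
A \emph{scale} is a function $\delta(a,t)=\operatorname{dist}(t,\Theta_a)^{-1}$, where $\Theta\subset\R^k\times\R$ is thin and contains $\R^k\times\{0\}$.
\end{df}

A scale is at least $1$ on $Z$, and the maximum of two scales is a scale.

\begin{lem}\label{lem:scale}
For any subanalytic matrix-valued function $g$ on $Z$, there is a scale $\delta$ such that $\|g'\|\lesssim\delta\|g\|$.
\end{lem}

\begin{proof}
We may suppose $g$ real and scalar. We use the preparation theorem of \cite{parusinski,lr}. On each piece of a finite subanalytic partition, it gives
$$ g(a,t)=b(a)\,|t-\theta(a)|^{q}\,u(\psi(a,t)) . $$
Here $q\in\mathbb Q$, the components of $\psi$ are bounded functions of the form $b_i(a)|t-\theta(a)|^{q_i}$, and $u$ is analytic without zeros near the closure of the image of $\psi$. Differentiation gives $|g'|\lesssim|g|/|t-\theta(a)|$.
\end{proof}

\subsection{Semiclassical operators}

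Our reference is \cite{zworski}. Let $M$ be $\R^n$ or a compact real analytic manifold of dimension $n$, and let $\|\cdot\|$ be the norm of $L^2(M)$. We consider $h$-pseudodifferential operators whose full symbols, in local coordinates, have expansions $\sum_{\nu\ge0}h^\nu p^{(\nu)}(x,\xi)$. Such an operator is called \emph{analytic at} $\rho\in T^*M$ if each $p^{(\nu)}$ is real analytic at $\rho$. No bound on the growth of $p^{(\nu)}$ with $\nu$ is required. The notion does not depend on the analytic chart or on the quantization.

A \emph{cut-off} is an operator $\chi$ of this kind which is compactly microlocalized. Its wave front set is denoted by $\WF(\chi)$. We will use the following standard properties.
\begin{enumerate}
\item A cut-off has norm $O(1)$ on $L^2$, and norm $O(h^{-n/2})$ from $L^2$ to $L^\infty$.
\item If $P$ is elliptic on $\WF(\chi)$, then $\chi=BP+O(h^\infty)$ for a cut-off $B$ with $\WF(B)\subset\WF(\chi)$.
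\item On $\R^n$, an affine symplectic change of variables in Weyl symbols is realized by a unitary conjugation.
\end{enumerate}
We denote by $\#$ the product of formal Weyl symbols, and we set $D=-i\partial$.

Let $P=(P_1,\dots,P_m)$ be a system of operators, with principal symbol $p:T^*M\to\C^m$. Let $E=E(h)\in\C^m$ be bounded.

\begin{df}
Let $\Omega\subset T^*M$ be open, and let $u=(u_h)$ be a family with $\|u_h\|=O(h^{-k})$ for some $k$. We say that $u$ is \emph{negligible on} $\Omega$ if $\|\chi u_h\|=O(h^\infty)$ for every cut-off with $\WF(\chi)\subset\Omega$. We say that $u$ is a \emph{microlocal solution} of $P-E$ on $\Omega$ if $\|\chi(P_j-E_j)u_h\|=O(h^\infty)$ for every such $\chi$ and every $j$.
\end{df}

\subsection{Holonomic systems and division}

For $\rho\in T^*M$, let $I_\rho$ be the ideal of $\C[[x,\xi]]$ generated by the Taylor series at $\rho$ of the functions $p_j-p_j(\rho)$.

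\begin{df}
The system $P$ is \emph{holonomic at} $\rho$ if the ring $\C[[x,\xi]]/I_\rho$ has Krull dimension at most $n$.
\end{df}

If $p$ is analytic, this means that the fibre through $\rho$ of the complexification of $p$ has dimension at most $n$ at $\rho$. For $m=n=1$, it only says that $p$ is not constant near $\rho$. For $m=n=2$, it says that the germs $p_j-p_j(\rho)$ have no common factor. It also holds everywhere if the $p_j$ are non-constant polynomials in $\xi$ whose parts of top degree have no common zero in $\C^n\setminus\{0\}$, as for the Toda and Calogero--Moser systems.

\begin{lem}\label{lem:plane}
Let $P$ be holonomic at $\rho$. In canonical coordinates, there is a real affine Lagrangian plane $L$ through $\rho$ such that the restriction of $I_\rho$ to $L$ has finite codimension.
\end{lem}

\begin{proof}
Take $\rho$ as the origin. The initial forms of the elements of $I_\rho$ define a cone $V\subset\C^{2n}$ of dimension at most $n$. The complex Lagrangian subspaces containing a given line form a variety of dimension $n(n-1)/2$. Hence those meeting $V\setminus\{0\}$ form a subvariety of the Lagrangian Grassmannian of dimension at most
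$$ n-1+n(n-1)/2<n(n+1)/2 . $$
Real points are Zariski dense in this Grassmannian, so there is a real $L$ with $L_\C\cap V=\{0\}$. The restricted initial forms generate all the monomials of some degree on $L$. By Nakayama's lemma, so does $I_\rho|_L$.
\end{proof}

We call the least possible value $r$ of this codimension the \emph{degree} of $P$ at $\rho$. After an affine symplectic change of variables, we may suppose that $\rho=(0,0)$ and that $L=\{x=0\}$ realizes the degree. Set $E_0=p(\rho)$, and let $e_1=1,e_2,\dots,e_r$ be monomials in $\xi$ forming a basis of $\C[[\xi]]/I_\rho|_L$. We regard $E\in\C^m$ as a real variable.

\begin{lem}\label{lem:division}
There is a neighbourhood $\Omega_0$ of $(0,0,E_0)$ such that every $f\in C_c^\infty(\Omega_0)$ can be written on $\Omega_0$ as
\begin{equation}\label{eq:division}
f(x,\xi,E)=\sum_{j=1}^m q_j(x,\xi,E)\,(p_j-E_j)+\sum_{l=1}^r c_l(x,E)\,e_l(\xi),
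\end{equation}
with smooth $q_j$ and $c_l$. If $p$ and $f$ are analytic germs, then \eqref{eq:division} holds with analytic germs $q_j$ and $c_l$.
\end{lem}

\begin{proof}
For germs, this is the preparation theorem for modules, due to Weierstrass in the analytic case and to Malgrange in the smooth case (\cite{malgrange}). It remains to find a neighbourhood independent of $f$.

Let $J$ be the ideal of germs generated by the $p_j-E_j$. Dividing the functions $\xi_ie_k$, we obtain a matrix $b_i(x,E)$ representing multiplication by $\xi_i$ modulo $J$. Then $w_i=\det(\xi_i-b_i)$ belongs to $J$. Moreover $w_i=\xi_i^r$ at $(x,E)=(0,E_0)$, since $b_i(0,E_0)$ is nilpotent. Choose a small product neighbourhood $\Omega_0$ on which the $w_i$ are combinations of the $p_j-E_j$, and on which \eqref{eq:division} holds for the monomials $\xi^\alpha$ with all $\alpha_i<r$. A Schwartz function of one variable can be divided, on the whole line, by a monic polynomial with small coefficients, smoothly in the coefficients and in any parameters (\cite[Section 7.5]{hormander}). Dividing $f$ successively by $w_1,\dots,w_n$ gives the result.
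\end{proof}

\section{Finiteness of microlocal solutions}

This section is devoted to the proof of the following result.

\begin{thm}\label{thm:main}
Let $\E\subset\C^m$ be compact. Let $\chi_0,\chi_1$ be cut-offs, with $\chi_1$ elliptic on $K=\WF(\chi_0)$. Suppose that $P$ is holonomic at every point of $K\cap p^{-1}(\E)$. There is a number $N$ with the following properties.
\begin{enumerate}
\item[(i)] Suppose that $P$ is analytic at these points. Then there are $C,h_0>0$ such that, for every $E\in\E$ and $h<h_0$, one can find $s\le C$ linear forms $\ell_1,\dots,\ell_s$ of norm at most $1$ on $L^2(M)$ satisfying
\begin{equation}\label{eq:main}
\|\chi_0u\|\le Ch^{-N}\Big(\max_i|\ell_i(u)|+\sum_j\|\chi_1(P_j-E_j)u\|\Big)+O(h^\infty)\|u\| .
\end{equation}
The remainder is uniform in $E$ and in $u\in L^2(M)$.
\item[(ii)] Without analyticity, the same holds for every $\ep>0$ with $s\le Ch^{-\ep}$, the constants depending on $\ep$.
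\end{enumerate}
If the degree of $P$ is at most $r$ on $K\cap p^{-1}(\E)$, one can take $N=nr^2+n/2+1$.
\end{thm}

\begin{proof}
By compactness of $K\times\E$ and a microlocal partition of unity, we may fix $(\rho,E_0)\in K\times\E$ and prove \eqref{eq:main} when $\WF(\chi_0)$ and $E$ lie in small neighbourhoods of $\rho$ and $E_0$. If $p(\rho)\ne E_0$, one of the $P_j-E_j$ is elliptic there, and no linear form is needed. The case $p(\rho)=E_0$ is Proposition \ref{prop:local}, which is proved in the next three subsections.
\end{proof}

\subsection{The case of ordinary differential systems}

The substitution $U=GV$ transforms the system $U'=AU$ into $V'=G[A]V$, where
$$ G[A]=G^{-1}AG-G^{-1}G' . $$
We have $(G_1G_2)[A]=G_2[G_1[A]]$. Set $c_r=r(r-1)/2$.

\begin{prop}\label{prop:reduction}
Let $A:Z\to M_r(\C)$ be subanalytic and let $\delta_0$ be a scale. Set $\kappa=1+\|A\|/\delta_0$. There are a subanalytic map $G:Z\to GL_r(\C)$ and a scale $\delta$ such that
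$$ \|G\|+\|G^{-1}\|\lesssim\kappa^{c_r} $$
and the off-diagonal entries of $G[A]$ are $O(\delta)$.
\end{prop}

\begin{proof}
We argue by induction on $r$, the case $r=1$ being trivial. We may treat separately the pieces of a finite subanalytic partition of $Z$. Subtracting a scalar matrix, we may suppose $\tr A=0$. The letter $\delta$ denotes a scale with $\delta\ge\delta_0$. It will be enlarged finitely many times, so that Lemma \ref{lem:scale} applies to all the functions already constructed.

\emph{Step 1: a companion form.}
For a row vector $\lambda(t)$, set $\lambda_0=\lambda$ and $\lambda_{j+1}=\lambda_j'+\lambda_jA$. At a given point, the values of $\lambda_0,\dots,\lambda_{r-1}$ can be prescribed by choosing the $(r-1)$-jet of $\lambda$. Hence, on an interval where $A(a,\cdot)$ is analytic, there is a polynomial $\lambda$ of degree less than $r$ such that $\lambda_0,\dots,\lambda_{r-1}$ are independent outside a finite set. We choose its coefficients subanalytically in $a$.

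In the unknowns $\lambda_jU$, the system has a companion matrix. Let $z^r+a_1z^{r-1}+\dots+a_r$ be its characteristic polynomial, and set
$$ \mu=\delta_0+\max_j|a_j|^{1/j} . $$
Passing to the unknowns $\mu^{-j}\lambda_jU$, we obtain a subanalytic $F$ such that
$$ F[A]=\mu C_0+O(\delta) . $$
Here $C_0$ is the bounded companion matrix with coefficients $a_j/\mu^j$. We have no bound on $F$ or $F^{-1}$.

\emph{Step 2: a controlled frame.}
Write $F=Q_1\Delta Q_2$, with $Q_1,Q_2$ unitary and $\Delta=\diag(d_1,\dots,d_r)$, $d_1\ge\dots\ge d_r>0$. Set $A_1=Q_1[A]$. The matrices $Q_1'$, $Q_2'$ and $\Delta^{-1}\Delta'$ are $O(\delta)$. Therefore
\begin{equation}\label{eq:A1}
\|A_1\|\lesssim\|A\|+\delta,\qquad \tr A_1=O(\delta),\qquad
\Delta^{-1}A_1\Delta=\mu Q_2C_0Q_2^{-1}+O(\delta).
\end{equation}
Define $\widetilde\Delta=\diag(\tilde d_1,\dots,\tilde d_r)$ by
$$ \tilde d_r=1,\qquad \tilde d_i/\tilde d_{i+1}=\min(d_i/d_{i+1},\kappa), $$
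and set $B=\widetilde\Delta^{-1}A_1\widetilde\Delta$. Thus $B_{ij}=(A_1)_{ij}\tilde d_j/\tilde d_i$.

If $i\ge j$, then $\tilde d_j/\tilde d_i\le d_j/d_i$. If $i<j$, then either $\tilde d_j/\tilde d_i=d_j/d_i$ or $\tilde d_j/\tilde d_i\le\kappa^{-1}$. Since $\|A_1\|/\kappa\lesssim\delta$, it follows from \eqref{eq:A1} that $\|B\|\lesssim\mu+\delta$. For $G_1=Q_1\widetilde\Delta$ we get
$$ \|G_1^{\pm1}\|\le\kappa^{r-1},\qquad G_1[A]=B+O(\delta) . $$
For any constant $T$, this proves the statement on the set where $\mu\le T\delta$. So we may restrict ourselves to the set where $\mu>T\delta$, with $T$ as large as we wish.

\emph{Step 3: splitting.}
If $T\ge2$, then $\max_j|a_j|^{1/j}\ge\mu/2$, so the spectral radius of $C_0$ is at least $1/(2r)$. By \eqref{eq:A1}, the matrix $B/\mu$ is similar to $C_0+O(1/T)$ and has trace $O(1/T)$. For large $T$, both the spectral radius of $B/\mu$ and the diameter of its spectrum are therefore bounded below by a positive constant. As $B$ is similar to $A_1$, the first bound gives $\mu\lesssim\|A\|+\delta$, whence
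\begin{equation}\label{eq:mu}
\mu/\delta\lesssim\kappa .
\end{equation}
By the second bound, the spectrum of the bounded matrix $B/\mu$ splits into two non-empty parts whose distance is bounded below. The corresponding spectral projectors are bounded, and after a partition their ranks are constant. Orthonormal bases of their images give a matrix $G_2$, bounded together with its inverse, such that $G_2^{-1}BG_2$ is block diagonal.

We claim that for each $\nu\ge1$, after a further change of frame bounded together with its inverse, the matrix of the system is $B_\nu+R_\nu$, where $B_\nu$ is block diagonal, $R_\nu$ is block off-diagonal, and
\begin{equation}\label{eq:split}
B_\nu=G_2^{-1}BG_2+O(\delta),\qquad \|R_\nu\|\lesssim\mu(\delta/\mu)^\nu .
\end{equation}
For $\nu=1$, the matrix $(G_1G_2)[A]$ has this form. Suppose that \eqref{eq:split} holds. If $T$ is large, the spectra of the two blocks of $B_\nu/\mu$ remain separated. The equation $[B_\nu,X]=-R_\nu$ then has a unique block off-diagonal solution. It satisfies $\|X\|\lesssim(\delta/\mu)^\nu$, and $\|X\|\le1/2$ for large $T$. We have
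$$ (1+X)[B_\nu+R_\nu]=B_\nu+(1+X)^{-1}(R_\nu X-X') . $$
After enlarging $\delta$, the last term is $O(\delta(\delta/\mu)^\nu)$. This gives \eqref{eq:split} for $\nu+1$ on the set where $\mu>T\delta$. Each time we enlarge $\delta$ or $T$, we set aside the part where $\mu\le T\delta$. There the current matrix is $O(\delta)$, so the statement already holds.

\emph{Step 4: conclusion.}
Take $\nu=2c_{r-1}+1$. We apply the inductive hypothesis to the two blocks of $B_\nu$, with the present $\delta$ in place of $\delta_0$. It gives a block diagonal $G_3$ with $\|G_3^{\pm1}\|\lesssim(\mu/\delta)^{c_{r-1}}$, such that the off-diagonal entries of $G_3[B_\nu]$ are bounded by a multiple of a scale. By \eqref{eq:split},
$$ \|G_3^{-1}R_\nu G_3\|\lesssim\mu(\delta/\mu)^{\nu-2c_{r-1}}=\delta . $$
By \eqref{eq:mu}, the total change of frame and its inverse are $O(\kappa^{r-1+c_{r-1}})=O(\kappa^{c_r})$.
\end{proof}

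\begin{prop}\label{prop:ode}
Suppose that the fibres $Z_a$ are open intervals. Let $A:Z\to M_r(\C)$ and $\Lambda(a)\ge1$ be subanalytic, with $\|A\|\le\Lambda$. There is a subanalytic family of finite sets $\Sigma_a\subset\overline{Z_a}$ such that
$$ \sup_{Z_a}|U|\lesssim\Lambda^{r^2}\Big(\max_{\Sigma_a}|U|+\sup_{Z_a}|U'-AU|\Big), $$
uniformly in $a$ and in the functions $U$ which are continuous on $\overline{Z_a}$ and $C^1$ on $Z_a$.
\end{prop}

\begin{proof}
Proposition \ref{prop:reduction} gives $G$ with $\|G^{\pm1}\|\lesssim\Lambda^{c_r}$ and $G[A]=D_0+O(\delta)$, where $D_0$ is diagonal. Choose a subanalytic unitary $Q$ such that $Q^{-1}G[A]Q$ is upper triangular. The entries below the diagonal of the normal matrix $Q^{-1}D_0Q$ are $O(\delta)$. In any $2\times2$ block decomposition of a normal matrix, the two off-diagonal blocks have the same Hilbert--Schmidt norm. Hence the entries above the diagonal of $Q^{-1}D_0Q$, and of $Q^{-1}G[A]Q$, are $O(\delta)$ too.

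In the rest of the proof, $\C^r$ carries the maximum norm. Set $H=GQS$, where $S=\diag(1,\eta,\dots,\eta^{r-1})$ and $\eta>0$ is a small constant. Then
$$ H[A]=\diag(\lambda_1,\dots,\lambda_r)+R_1+R_2,\qquad
\|R_1\|\le\frac{\delta}{8r},\qquad \|R_2\|\lesssim\|Q'\| . $$
We have $\delta'/\delta=\pm\delta$. So at each point, at least one of the $r+1$ numbers $\sigma\in\{0,1/r,\dots,1\}$ satisfies
\begin{equation}\label{eq:gap}
|\operatorname{Re}\lambda_i+\sigma\delta'/\delta|\ge\frac{\delta}{2r}\qquad(i=1,\dots,r),
\end{equation}
because each $i$ excludes at most one of them.

We choose $\Sigma_a$ containing the ends of $Z_a$, so that on each component $J=(\alpha,\beta)$ of $Z_a\setminus\Sigma_a$ the following conditions hold.
\begin{enumerate}
\item All the functions above are analytic, and $\delta=|t-\theta|^{-1}$ for a point $\theta\notin J$.
\item Either $\delta>\Lambda$ throughout $J$, or $\delta\le\Lambda$ throughout $J$.
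\item One value of $\sigma$ satisfies \eqref{eq:gap} throughout $J$.
\item We have $\int_J\|R_2\|\le1/4$.
\end{enumerate}
For the last condition, it suffices that the real and imaginary parts of the entries of $Q$ be monotone on $J$ and stay in one interval of a fixed fine subdivision of $[-1,1]$. Thus the $\Sigma_a$ can be taken to form a subanalytic family.

Set $f=U'-AU$. If $\delta>\Lambda$ on $J$, then $J$ has length at most $1/\Lambda$. Gronwall's inequality gives $\sup_J|U|\lesssim|U(\alpha)|+\sup_J|f|$.

Otherwise, set $W=\delta^\sigma H^{-1}U$ and $g=\delta^\sigma H^{-1}f$. Then
$$ W_i'=(\lambda_i+\sigma\delta'/\delta)W_i+\big((R_1+R_2)W+g\big)_i . $$
Let $[\alpha',\beta']\subset J$. We integrate the $i$-th equation from $\alpha'$ if the real part of its coefficient is negative, and from $\beta'$ if it is positive. By \eqref{eq:gap}, the propagator from $\tau$ to $t$ has modulus at most $\exp(-|\int_\tau^t\delta|/2r)$. Hence $R_1$ and $R_2$ each contribute at most $\frac14\sup|W|$. On $[\alpha',\beta']$ we obtain
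$$ \sup|W|\le|W(\alpha')|+|W(\beta')|+\tfrac12\sup|W|+2\sup|g| . $$
Now $|U|\lesssim\Lambda^{c_r}|W|$, $|W|\lesssim\Lambda^{c_r+1}|U|$ and $|g|\lesssim\Lambda^{c_r+1}|f|$. Since $2c_r+1\le r^2$, we conclude by letting $\alpha'\to\alpha$ and $\beta'\to\beta$.
\end{proof}

\subsection{The case of connections}

Let $\Pi=[-1,1]^n$. For matrix-valued functions $A=(A_1,\dots,A_n)$ on $\Pi$, set $\nabla_AU=(\partial_jU-A_jU)_j$. No integrability condition is assumed. We are interested in finite sets $\Sigma\subset\Pi$ such that
\begin{equation}\label{eq:sampling}
\sup_\Pi|U|\le C\Lambda^{nr^2}\Big(\max_\Sigma|U|+\sup_\Pi|\nabla_AU|\Big)
\qquad\text{for all }U\in C^1(\Pi;\C^r).
\end{equation}
Note that \eqref{eq:sampling} remains true, with $2C$ in place of $C$, after a perturbation of $A$ of size at most $(2C)^{-1}\Lambda^{-nr^2}$.

\begin{prop}\label{prop:connection}
Let $A(a,x)$ be a subanalytic family of $n$-tuples of $r\times r$ matrices on $\Pi$. There is a constant $C$ such that, for every $a$ and every $\Lambda\ge1$ with $\|A_j(a,\cdot)\|\le\Lambda$ for all $j$, inequality \eqref{eq:sampling} holds for a set $\Sigma$ with at most $C$ points.
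\end{prop}

\begin{proof}
We include $\Lambda$ among the parameters $a$. Let $Y_a\subset\Pi$ be a subanalytic family of sets of dimension at most $d$, where $d\ge1$. We are going to construct a subanalytic family $Y'_a\subset\Pi$, of dimension at most $d-1$, such that
\begin{equation}\label{eq:descent}
\sup_{Y_a}|U|\lesssim\Lambda^{r^2}\Big(\sup_{Y'_a}|U|+\sup_\Pi|\nabla_AU|\Big).
\end{equation}

By cell decomposition, we may suppose that the total space of the family is a cell. If its fibres have dimension less than $d$, we take $Y'=Y$. Otherwise, there is a coordinate projection $\pi:\R^n\to\R^{d-1}$ such that the sets $Y_a\cap\pi^{-1}(b)$ have dimension at most $1$. We decompose them, subanalytically in $(a,b)$, into boundedly many points and analytic arcs. We cut the arcs further so that, along each of them, a fixed coordinate of the tangent vector has maximal modulus. Taking this coordinate as parameter, we get parametrizations $\gamma(t)$ by subintervals of $(-1,1)$ with $|\gamma_j'|\le1$. They extend continuously to the ends.

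Set $A_\gamma=\sum_j\gamma_j'\,A_j\circ\gamma$. Then $\|A_\gamma\|\le n\Lambda$ and
$$ |(U\circ\gamma)'-A_\gamma\,U\circ\gamma|\lesssim\sup_\Pi|\nabla_AU| . $$
We apply Proposition \ref{prop:ode} with parameters $(a,b)$. Let $Y'_a$ be the union, over all $b$, of the points of the decomposition and of the images under $\gamma$ of the resulting finite sets. There are finitely many such points for each $b\in\R^{d-1}$, so $\dim Y'_a\le d-1$. Moreover \eqref{eq:descent} holds.

Starting from $Y_a=\Pi$, after $n$ steps we reach a subanalytic family of finite sets. Their cardinality is bounded.
\end{proof}

The constant $C$ depends on the family, but the exponent $nr^2$ does not. This allows us to approximate the coefficients.

\begin{cor}\label{cor:smooth}
Let $\ep>0$ and constants $C_\alpha$, $\alpha\in\mathbb N^n$, be given. There is a constant $C$ with the following property. If $\Lambda\ge C$ and $\|\partial^\alpha A_j\|\le C_\alpha\Lambda$ on $\Pi$ for all $\alpha$ and $j$, then \eqref{eq:sampling} holds for a set $\Sigma$ with at most $C\Lambda^\ep$ points.
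\end{cor}

\begin{proof}
Divide $\Pi$ into $O(\Lambda^\ep)$ cubes of side comparable to $\Lambda^{-\ep/n}$. Fix $d$ with $d\ep/n\ge nr^2+2$. On each cube, $A$ differs from a Taylor polynomial of degree $d$ by $O(\Lambda^{-nr^2-1})$. We rescale the cube to $\Pi$ and apply Proposition \ref{prop:connection} to the family of all polynomial matrices of degree at most $d$. For large $\Lambda$, the Taylor remainder is an admissible perturbation. We take for $\Sigma$ the union of the sets so obtained.
\end{proof}

\subsection{The case of a characteristic point}

\begin{prop}\label{prop:local}
Let $P$ be holonomic of degree $r$ at $\rho$, and let $\chi_1$ be elliptic at $\rho$. Then conclusion (ii) of Theorem \ref{thm:main} holds with $N=nr^2+n/2+1$, for $\WF(\chi_0)$ in a neighbourhood of $\rho$ and $E$ in a neighbourhood of $E_0=p(\rho)$. If $P$ is analytic at $\rho$, so does conclusion (i).
\end{prop}

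\begin{proof}
Using an analytic chart and an affine symplectic map, we reduce to Weyl operators on $\R^n$, in the situation of Lemma \ref{lem:division}. We denote the formal symbol of $P_j$ by the same letter.

\emph{Step 1: division of formal symbols.}
We construct formal series in $h$ such that
\begin{equation}\label{eq:formal}
\xi_ie_k=\sum_l a_{ikl}(x,E,h)\,\#\,e_l+\sum_j q_{ikj}\,\#\,(P_j-E_j)
\end{equation}
on a neighbourhood of $(0,0,E_0)$. If this identity holds modulo $h^\nu$, we divide the coefficient of $h^\nu$ in the error by Lemma \ref{lem:division}. This gives the identity modulo $h^{\nu+1}$.

Set $\nu_0=nr^2+1$. In the analytic case, we use the division of analytic germs for $\nu\le\nu_0$, which shrinks the neighbourhood finitely many times. At all other steps, we multiply the error by a compactly supported function and use the smooth division. These functions can be taken equal to $1$ on a decreasing sequence of open sets, all containing a fixed neighbourhood of $(0,0,E_0)$. Then \eqref{eq:formal} holds to all orders on that neighbourhood. We denote by $a_i(x,E,h)$ a Borel sum of the matrix $(a_{ikl})_{k,l}$.

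\emph{Step 2: reduction to a connection.}
The origin is an isolated zero of $p(0,\cdot)-E_0$. Hence we can choose a small $\eta>0$, and then a small cube $\Pi_0$ centred at $0$ and a small closed ball $\E_0$ centred at $E_0$, such that
\begin{equation}\label{eq:elliptic}
p(x,\xi)\ne E\qquad\text{for }x\in4\Pi_0,\quad \eta\le|\xi|\le2\eta,\quad E\in\E_0 .
\end{equation}
We may suppose that \eqref{eq:formal} holds, and that $\chi_1$ is elliptic, near $4\Pi_0\times\{|\xi|\le2\eta\}$. Let $\chi$ be a cut-off whose Weyl symbol is supported in this set and equal to $1$ on $3\Pi_0\times\{|\xi|\le\eta\}$. For $u\in L^2$, set
$$ U=\big(e_k(hD)\chi u\big)_{k=1,\dots,r} . $$

Let $\varphi(x)$ be smooth, supported in $2\Pi_0$ and equal to $1$ on $\Pi_0$. Consider the cut-off
$$ T_{ik}=\varphi\Big(hD_i\,e_k(hD)-\sum_l a_{ikl}\,e_l(hD)\Big)\chi . $$
Near each point of its support, its formal symbol lies in the left ideal generated by the $P_j-E_j$. This follows from \eqref{eq:formal} where $|\xi|<\eta$, and from \eqref{eq:elliptic} elsewhere. Multiplying on the left by a partition of unity, we obtain
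$$ T_{ik}=\sum_jB_{ikj}\,\chi_1(P_j-E_j)+O(h^\infty), $$
with cut-offs $B_{ikj}$, uniformly for $E\in\E_0$. The remainder is $O(h^\infty)$ from $L^2$ to $L^\infty$. Setting $A_i=\sqrt{-1}\,h^{-1}a_i$, we deduce
\begin{equation}\label{eq:nabla}
\sup_{\Pi_0}|\nabla_AU|\lesssim h^{-1-n/2}\sum_j\|\chi_1(P_j-E_j)u\|+O(h^\infty)\|u\| .
\end{equation}
On the other hand, $U_1=\chi u$. If $\WF(\chi_0)$ lies in the interior of $\Pi_0\times\{|\xi|\le\eta\}$, it follows that
\begin{equation}\label{eq:lower}
\|\chi_0u\|\lesssim\sup_{\Pi_0}|U|+O(h^\infty)\|u\| .
\end{equation}

\emph{Step 3: the linear forms.}
We rescale $\Pi_0$ to $\Pi$ and take for $\Lambda$ a large multiple of $1/h$. In the analytic case, let $\widetilde A$ be obtained from $A$ by keeping the terms of the $a_i$ of order at most $\nu_0$. If $\Pi_0$ and $\E_0$ are small, $\widetilde A$ is a subanalytic family with parameters $(E,h)$. Proposition \ref{prop:connection} gives \eqref{eq:sampling} for $\widetilde A$, with a set $\Sigma$ of bounded cardinality. Since $A-\widetilde A=O(h^{nr^2+1})$, the same inequality holds for $A$ when $h$ is small. In the smooth case, Corollary \ref{cor:smooth} gives it with $O(h^{-\ep})$ points.

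The linear forms $u\mapsto h^{n/2}U_k(x)$, for $x\in\Sigma$ and $1\le k\le r$, are uniformly bounded on $L^2$. We take for the $\ell_i$ a fixed small multiple of them. Then \eqref{eq:lower}, \eqref{eq:sampling} and \eqref{eq:nabla} give \eqref{eq:main}.
\end{proof}

\section{Quantum integrable systems}

\subsection{Microlocal solutions and joint spectra}

\begin{cor}\label{cor:rank}
Let $\Omega'\Subset\Omega\subset T^*M$ be open and let $\E\subset\C^m$ be compact. Suppose that $P$ is analytic and holonomic on $\Omega\cap p^{-1}(\E)$. There is an integer $s$ with the following property. For any function $E(h)\in\E$ and any microlocal solutions $u_0,\dots,u_s$ of $P-E$ on $\Omega$, there are scalars $z_i(h)$, with $\sum|z_i(h)|^2=1$, such that $\sum z_iu_i$ is negligible on $\Omega'$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} with $\chi_0$ elliptic on $\overline{\Omega'}$ and $\WF(\chi_1)\subset\Omega$. Let $s$ bound the number of linear forms. For each $h$, choose a unit vector $z(h)$ such that $\sum z_iu_i$ is annihilated by all of them.
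\end{proof}

We say that $P$ is \emph{elliptic at infinity} over $\E$ if there is a cut-off $\chi_0$ such that
$$ \|(1-\chi_0)u\|\le C\sum_j\|(P_j-E_j)u\|+O(h^\infty)\|u\| $$
for $E\in\E$ and $u$ in the domains of the $P_j$. This holds, for instance, if $M$ is compact and $P_1$ is a Schr\"odinger operator.

\begin{thm}\label{thm:spectrum}
Let $P_1,\dots,P_n$ be self-adjoint, with commuting spectral projectors, and let $\E\subset\R^n$ be compact. Suppose that $P$ is elliptic at infinity over $\E$ and holonomic on $p^{-1}(\E)$. Let $N$ be as in Theorem \ref{thm:main}. For $E\in\E$, let $\mathcal H_{E,h}$ be the joint spectral subspace of the ball of centre $E$ and radius $h^{N+1}$. The following statements hold uniformly in $E$, as $h\to0$.
\begin{enumerate}
\item[(i)] We have $\dim\mathcal H_{E,h}=O(h^{-\ep})$ for every $\ep>0$.
\item[(ii)] If $P$ is analytic on $p^{-1}(\E)$, then $\dim\mathcal H_{E,h}=O(1)$. Every normalized family with $\|(P_j-E_j)u_h\|=O(h^\infty)$ for all $j$ is then, up to $O(h^\infty)$, a sum of boundedly many joint eigenfunctions.
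\end{enumerate}
\end{thm}

\begin{proof}
On the common kernel of the forms $\ell_i$, inequality \eqref{eq:main} and ellipticity at infinity give
$$ \|u\|\le Ch^{-N}\sum_j\|(P_j-E_j)u\| $$
for small $h$. On $\mathcal H_{E,h}$, the right-hand side is $O(h)\|u\|$. Hence the map $(\ell_1,\dots,\ell_s)$ is injective on $\mathcal H_{E,h}$, which gives both bounds. By the spectral theorem, the distance from $u$ to $\mathcal H_{E,h}$ is at most $h^{-N-1}\sum_j\|(P_j-E_j)u\|$. This gives the last assertion.
\end{proof}

Let us also treat the homogeneous setting of \cite{cdv80,tz}. We denote by $\Delta$ the non-negative Laplacian of a compact analytic Riemannian manifold $M$.

\begin{cor}\label{cor:laplace}
Let $P_1=\sqrt\Delta,P_2,\dots,P_n$ be commuting self-adjoint classical pseudodifferential operators of order $1$. Suppose that the homogeneous terms of their symbols are analytic, and that the complexified fibres of $p$ have dimension $n$ at every point of $T^*M\setminus0$. Then there are $C$ and $N$ such that, for $|\lambda|\ge1$, at most $C$ joint eigenvalues, counted with multiplicity, lie within distance $|\lambda|^{-N}$ of $\lambda\in\R^n$. In particular, the joint multiplicities are bounded.
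\end{cor}

\begin{proof}
We may suppose $|\lambda|$ large. Set $h=1/|\lambda|$ and $E=h\lambda$, a point of the unit sphere. Away from the zero section, the $hP_j$ are semiclassical operators, and they form an analytic holonomic system. The $P_j$ are relatively bounded with respect to $P_1$, so $\lambda_1$ is comparable to $|\lambda|$ if the ball contains a joint eigenvalue. Hence there is a fixed $f\in C_c^\infty(0,\infty)$ such that $u=f(h^2\Delta)u$ on the span of the eigenfunctions under consideration. We take $\chi_0=f(h^2\Delta)$, choose $\chi_1$ microlocalized away from the zero section, and argue as in Theorem \ref{thm:spectrum}.
\end{proof}

\subsection{Sharpness of the hypotheses}

The exponent $N$ has to grow with the degree. Indeed, $(hD)^{2k}+x^{2k}$ is unitarily equivalent to $h^k(D^{2k}+x^{2k})$, so the number of its eigenvalues below $h^{k-\ep}$ is unbounded. The next two statements concern holonomicity and analyticity.

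\begin{prop}
There is a quantum integrable system on $\R^2$, with polynomial symbols, whose moment map is proper and has real fibres of dimension at most $2$, and which has a joint eigenvalue of multiplicity $h^{-1/2}$ along a sequence $h\to0$.
\end{prop}

\begin{proof}
Set $I_j=\frac12(h^2D_j^2+x_j^2)$ and $H=I_1+I_2$, and take
$$ P_1=H^2-h,\qquad P_2=(H^2-h)I_1 . $$
The principal symbol is $(H^2,H^2I_1)$. Its real fibres are the joint level sets of $I_1$ and $I_2$, which are tori of dimension at most $2$. The operator $H$ has the eigenvalue $kh$ with multiplicity $k$. For $h=k^{-2}$, the joint eigenvalue $(0,0)$ therefore has multiplicity $k=h^{-1/2}$.
\end{proof}

In this example the complex fibre $\{H=0\}$ has dimension $3$.

\begin{prop}
Let $\omega(h)\ge1$ be $O(h^{-\ep})$ for every $\ep>0$. There are a real smooth function $V$ on the circle and a sequence $h_k\to0$ such that, for $h=h_k$, the operator $P=h^2D^2+hV$ has at least $\omega(h_k)$ eigenvalues in an interval of length $O(h_k^\infty)$.
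\end{prop}

\begin{proof}
Set $m_k=\lceil\omega(h_k)\rceil$ and $w_k=2^{-k}/m_k$. By the hypothesis on $\omega$, we can choose $h_k\to0$ so that $w_k^{k+2}\ge h_k^{1/2}$. Take disjoint arcs of lengths $2^{1-k}$, $k\ge1$, and divide the $k$-th arc into $m_k$ intervals of length $2w_k$. Fix a non-zero function $\varphi\ge0$ in $C_c^\infty(-1,1)$. On such an interval, with centre $c$, set
$$ V(x)=-w_k^k\,\varphi(y),\qquad y=(x-c)/w_k . $$
Extended by zero, $V$ is smooth. On the same interval, for $h=h_k$, we have
$$ P=h_kw_k^k\big(\hbar_k^2D_y^2-\varphi(y)\big),\qquad \hbar_k^2=h_kw_k^{-k-2}\le h_k^{1/2} . $$
The ground state of $\hbar^2D^2-\varphi$ on $\R$ is $O(\hbar^\infty)$, with its derivatives, outside $\supp\varphi$. Cutting it off, we obtain a quasimode of $P$ supported in the interval, with error $O(h_k^\infty)$. The $m_k$ quasimodes so constructed have disjoint supports and the same energy. The spectral theorem gives the result.
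\end{proof}

The principal symbol $\xi^2$ of this operator satisfies the holonomicity condition everywhere. Hence the bound $O(h^{-\ep})$ in Theorems \ref{thm:main} and \ref{thm:spectrum} cannot be improved for smooth symbols.

\end{document}
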